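\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hel}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Ord}{\operatorname{Ord}}
\newcommand{\Wr}{\operatorname{wr}}
\newcommand{\eps}{\varepsilon}

\title{The upsilon invariant and the helicity of rough flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that helicity is a topological invariant of flows in $\R^3$ or $S^3$ whenever the orbits have finite mean length and the Gauss integral converges absolutely. The vector field need not be differentiable or continuous, the singular set may be any closed set, and the invariant measure need not be a volume. In particular, the result applies to volume-preserving flows of fields with finite energy. The proof extracts from $\Upsilon_K(t)$ a concordance homomorphism which measures the writhe of large bundles of strands and ignores any amount of braiding among few strands. We also show that $\Upsilon_K$ is linear on an interval of length comparable to $c(K)^{-1/2}$, where $c(K)$ is the crossing number.
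\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Helicity is a quadratic invariant of a divergence-free vector field $X$ on $M=\R^3$ or $S^3$. Writing $G$ for the Gauss linking form of $M$, it is given by
\begin{equation}\label{eqn:helicity}
\Hel(X)=\iint G_{x,y}\big(X(x),X(y)\big)\,dx\,dy .
\end{equation}
Arnold \cite{Arn86} identified $\Hel(X)$ with the average linking number of two long orbits. He asked whether it is preserved when the flow is conjugated by a volume-preserving homeomorphism, and whether it can be defined for flows which are only continuous; see also \cite[\S 1.4]{Ghy07}. The difficulty is that long orbits must be closed up by short arcs, and a homeomorphism may wind these arcs arbitrarily. After partial results in \cite{GG97,MS13}, Edtmair--Seyfaddini \cite{ES25} proved invariance for smooth, nowhere vanishing, exact fields on any closed 3-manifold. They also extended helicity to a class of continuous flows without rest points. Their extension takes values in an abstract group, and their main theorem identifies it with the integral for smooth fields.

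The integral (\ref{eqn:helicity}), however, makes sense for every field of finite energy. Much of the interest in Arnold's questions comes from such fields, since one wants to know whether helicity survives when a fluid develops singularities; see \cite[\S 1.2]{ES25}, where this point is credited to Tao, and compare \cite{GKN26}. For example, if two merely continuous fields have conjugate flows, do their helicities agree? One may ask the same for invariant measures other than the volume, the setting of \cite{GG97,CI99}. In this note we answer both questions.

\begin{definition}
A \textit{measured flow} $(\phi,\mu)$ is a continuous flow $\phi$ on an open set $\Omega\subset M$, together with a finite invariant Borel measure $\mu$ of bounded support which gives no mass to any single nonconstant periodic orbit. Let $\gamma_x$ be the path $\phi_s(x)$, $0\le s<1$. We call $(\phi,\mu)$ \textit{summable} if
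$$\int \operatorname{length}(\gamma_x)\,d\mu(x)<\infty \qquad\text{and}\qquad \iint\Big(\int_{\gamma_x\times\gamma_y}|G|\Big)\,d\mu(x)\,d\mu(y)<\infty .$$
Its \textit{helicity} $\Hel(\phi,\mu)$ is the second integral with $G$ in place of $|G|$.
\end{definition}

\begin{theorem}\label{thm:main}
Let $(\phi,\mu)$ and $(\phi',\mu')$ be summable measured flows. Suppose that an orientation-preserving homeomorphism $h$ of $M$ conjugates $\phi$ to $\phi'$ and carries $\mu$ to $\mu'$. Then
$$\Hel(\phi,\mu)=\Hel(\phi',\mu').$$
\end{theorem}

Nothing is assumed about the rest points, or about the behavior of the flow near $M\setminus\Omega$. The hypothesis is easy to check in the two cases mentioned above.

\begin{corollary}\label{cor:main}
A measured flow is summable in each of the following cases.
\begin{enumerate}
\item $\mu$ is the volume on $\Omega$, and almost every orbit is an absolutely continuous integral curve of a field $X\in L^{3/2}(\Omega)$. Here $\Hel(\phi,\mu)=\Hel(X)$.
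\item $\phi$ is generated by a Lipschitz vector field on $M$.
\end{enumerate}
Hence any two such flows which are conjugate as in Theorem~\ref{thm:main} have the same helicity.
\end{corollary}

\begin{remark}
The exponent $3/2$ is the natural one: the rescaling $r^{-2}X(\cdot/r)$ preserves helicity, and tends to zero with $r$ in $L^q$ for every $q<3/2$. Theorem~\ref{thm:main} also assigns a canonical real helicity to any measured flow which is conjugate to a summable one. We say nothing about flows outside this class and, unlike \cite{ES25}, we do not treat other 3-manifolds.
\end{remark}

Our tool is the invariant $\Upsilon_K(t)$ of Ozsv\'ath--Stipsicz--Szab\'o \cite{OSS17}. Ballinger--Dunkerley \cite{BD26} regard $t$ as a color carried by a strand, which adds when parallel strands merge. In their foam and twisting inequalities, $\Upsilon$ follows a colored writhe which is quadratic in the colors, and the error in the foam inequality is only linear in the colors. For us, color will be flux. The quadratic term is then a helicity, and it dominates the errors when the total flux is large. We isolate it by setting
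$$\Psi_n(K)=n^2\Big(\tfrac12\Upsilon_K\big(\tfrac4n\big)-\Upsilon_K\big(\tfrac2n\big)\Big).$$
To use $\Psi_n$ without any smoothness, we need to control it by crossings alone.

\begin{theorem}\label{thm:crossing}
There is a constant $C$ such that, for every nontrivial knot $K\subset S^3$, the function $\Upsilon_K$ is linear on $[0,C^{-1}c(K)^{-1/2}]$, and $|\Psi_n(K)|\le C\,c(K)$ for all $n\ge C$.
\end{theorem}

We prove this in \S~\ref{sec:psi}, where we also show that $\Psi_n$ barely changes when a simple tangle on fewer than about $n$ strands is replaced by another. This makes the closing arcs invisible. In \S~\ref{sec:writhe} we show that $\Psi_n$ is close to the writhe of a diagram in which most crossings join strands of very different heights. In \S~\ref{sec:flows} we study projections of flows, and in \S~\ref{sec:proof} we build one link from orbits whose $\Psi_n$ approximates both helicities.

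\section{Acknowledgments}

The point of view on $\Upsilon$ comes from \cite{BD26}, although the particular inequalities and values we need go back to \cite{OSS17}. Combining spectral invariants so that local contributions cancel, and then recovering a classical invariant in a limit, is the strategy used for the Calabi invariant in \cite{CHMSS22}. Linearity of $\Upsilon$ near $0$ was related to braid index by Feller--Krcatovich \cite{FK17}. Cutting torus links into pieces follows Baader \cite{Baa12}, and bounding crossings by the $L^{3/2}$ norm follows Freedman--He \cite{FH91}. Concordance invariants of long orbits were studied in \cite{GG01,Baa11}.

\section{The quadratic part of $\Upsilon$}\label{sec:psi}

Links are tame and oriented, bands respect orientations, and $|L|$ is the number of components of $L$. The constants implicit in $O(\cdot)$ are absolute throughout the paper, and $n$ exceeds an absolute constant. We use the following facts.

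\begin{enumerate}
\item[(a)] $\Upsilon$ is additive under connected sum, changes sign under mirroring, and satisfies $|\Upsilon_K(t)|\le t\,g_4(K)$ for $t\in[0,1]$ \cite{OSS17}. So if two knots differ by $b$ bands, their values of $\Psi_n$ differ by at most $2nb$.
\item[(b)] The twisting inequality of \cite[\S 7]{BD26} is an equality for a full twist on $a$ strands (see also \cite{OSS17,FK17}):
$$\Upsilon_{T(a,a+1)}(t)=-\min_{k\in\mathbb Z}\Big\{\tbinom{a+k}{2}t+\tbinom k2(2-t)\Big\}.$$
\item[(c)] Let $\Ord(K)$ be the torsion order of $\mathrm{HFK}^-(K)$. It is unchanged by mirroring, is less than the bridge index, and changes by at most $b$ under $b$ bands. Also $\Ord(K_1\#K_2)=\max_i\Ord(K_i)$ \cite[\S\S 1, 3]{JMZ20}.
\end{enumerate}

Completing the square in (b) gives $\Upsilon_{T(a,a+1)}(t)=-\frac14t(2-t)a^2+e$ with $0\le e\le ta/2$. Therefore
\begin{equation}\label{eqn:torus}
\Psi_n\big(T(a,a+1)\big)=a^2+O(na).
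\end{equation}

\subsection{Torsion order and locality}

\begin{lemma}\label{lem:linear}
We have $\Upsilon_K(t)=-t\,\tau(K)$ for $0\le t\le 2/(\Ord(K)+1)$. In particular, $\Psi_n(K)=0$ if $\Ord(K)+1\le n/2$.
\end{lemma}

\begin{proof}
Recall that $-\frac12\Upsilon_K(t)$ is the least $s$ such that the generator of $H_0(\mathrm{CFK}^\infty(K))$ has a representative supported in $(1-\frac t2)i+\frac t2j\le s$ \cite{Liv17}. Put $o=\Ord(K)$. By definition, in any column $\{i=\text{const}\}$, a vertical boundary supported in $j\le s$ bounds a chain supported in $j\le s+o$.

Represent the generator by $x=x_0+x_1+\cdots$, with $x_q$ in the column $i=-q$ and $x_0$ supported in $j\le\tau(K)$. We arrange inductively that $x_q$ is supported in $j\le\tau(K)+qo$. The vertical boundary of $x_q$ is part of $\partial(x_0+\dots+x_{q-1})$, so it is supported in $j\le\tau(K)+(q-1)o$. It is therefore the vertical boundary of a degree-zero chain $y$ with the required support. The homology of the column lies in degree $-2q\ne0$, so $x_q-y$ is the vertical boundary of some $u$. Replace $x$ by $x-\partial u$.

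The process stops because the degree-zero part of the complex is finite-dimensional. If $t(o+1)\le2$, the resulting cycle shows that $\Upsilon_K(t)\ge-t\tau(K)$. The mirror of $K$ gives the opposite inequality.
\end{proof}

A \textit{fusion} of a link $L$ is a knot obtained from it by $|L|-1$ bands. For each link type fix a fusion $K$ of least torsion order, and put $\Ord(L)=\Ord(K)$ and $\Psi_n(L)=\Psi_n(K)$. These are preserved by orientation-preserving homeomorphisms, since equivalent tame links are smoothly isotopic \cite{Moi77}.

\begin{lemma}\label{lem:split}
If $b$ bands turn $L$ into a split union of links $L_i$, then
$$\Psi_n(L)=\sum_i\Psi_n(L_i)+O\big(n(b+|L|)\big),\qquad \Ord(L)=\max_i\Ord(L_i)+O(b+|L|).$$
\end{lemma}

\begin{proof}
Any fusion of $L$ is at most $2(b+|L|)$ bands away from the connected sum of any fusions of the $L_i$. Apply (a) and (c).
\end{proof}

\begin{definition}
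A \textit{tangle} $\cT$ is a tame union of $|\cT|$ disjoint proper arcs in a ball. Its \textit{size} is the minimum of $|\cT|+|\Lambda|+\Ord(\Lambda)$ over all links $\Lambda$ which meet some tame ball in a homeomorphic copy of $\cT$.
\end{definition}

\begin{example}\label{exmp:size}
Suppose that $\cT$ is the intersection of a ball with a braid in a larger ball. Discard the strands which miss the smaller ball. The rest form a trivial tangle, which embeds in an unlink, so $\cT$ has size at most $2|\cT|$.

Suppose instead that $\cT$ lies in the product of a convex polygon and an interval, and that the height has at most one interior extremum on each arc. Then $\cT$ can be closed up and fused to a knot of bridge index $O(|\cT|)$, so it has size $O(|\cT|)$ by (c).
\end{example}

\begin{proposition}\label{prop:local}
Suppose $L$ and $L'$ agree outside some disjoint balls, and meet these in tangles $\cT_j$ and $\cT_j'$ of size at most $s$. Put $m=|L|+\sum_j|\cT_j|$. Then $\Ord(L')\le\Ord(L)+O(s+m)$. If $n/s$ exceeds an absolute constant, then also
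$$\Psi_n(L)-\Psi_n(L')=O(nm).$$
\end{proposition}

\begin{proof}
On the boundary of each ball choose disjoint arcs joining the incoming endpoints to the outgoing ones. Bands along these arcs turn $L$ into the split union of a link $L_{\rm out}$ and closures $\widehat{\cT}_j$ of the tangles. They turn $L'$ into the split union of the same $L_{\rm out}$ and closures $\widehat{\cT}_j'$.

The same bands split $\widehat{\cT}_j$ off a link $\Lambda$ which realizes the size of $\cT_j$. So $\Ord(\widehat{\cT}_j)=O(s)$ by Lemma~\ref{lem:split}, and likewise for $\widehat{\cT}_j'$. If $n/s$ is large, $\Psi_n$ vanishes on all these closures by Lemma~\ref{lem:linear}. Both claims now follow from Lemma~\ref{lem:split}.
\end{proof}

\subsection{Crossing number}

Suppose a simple closed curve meets a diagram transversely in $2m>0$ points. Two adjacent points have opposite signs, and a flat band along the curve removes them. Thus $m$ bands split the diagram in two without changing its crossings. We call this \textit{cutting} along the curve.

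A diagram can also be fused without adding crossings. Smooth a crossing between different components if there is one, and otherwise take a connected sum.

\begin{proof}[Proof of Theorem~\ref{thm:crossing}]
Take a minimal diagram of $K$, with $c$ crossings. By the planar separator theorem \cite{AST94}, some simple closed curve meets it only in crossings, passes through $O(\sqrt c)$ of them, and has at most $2c/3$ of them on each side. Push the curve off the crossings, cut along it, and fuse both parts. Then $K$ is $O(\sqrt c)$ bands away from some $K_1\#K_2$, where
$$c(K_1)+c(K_2)\le c\qquad\text{and}\qquad c(K_i)\le 3c/4,$$
provided that $c$ exceeds an absolute constant.

By (c), $\Ord(K)\le\max_i\Ord(K_i)+O(\sqrt c)$. Iterating and summing a geometric series gives $\Ord(K)=O(\sqrt c)$. Lemma~\ref{lem:linear} now gives the first claim. It also gives an absolute $\theta>0$ such that $\Psi_n$ vanishes on knots with at most $\theta n^2$ crossings.

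For the second claim, keep splitting every knot with more than $\theta n^2$ crossings. Splitting a knot with $c'$ crossings changes the sum of the values of $\Psi_n$ by $O(n\sqrt{c'})$. Put $c_j=(4/3)^j\theta n^2$ for $j\ge0$. Among the knots that occur with crossing number in $(c_j,c_{j+1}]$, none descends from another, so there are at most $c/c_j$ of them. Hence
$$|\Psi_n(K)|=O\Big(\sum_{j\ge0}n\,c\,c_j^{-1/2}\Big)=O(c).\qedhere$$
\end{proof}

For a link with a diagram of $c$ crossings, fusing gives
\begin{equation}\label{eqn:apriori}
\Ord(L)=O(\sqrt c),\qquad \Psi_n(L)=O(c+n|L|).
\end{equation}

\section{A writhe formula for $\Psi_n$}\label{sec:writhe}

Fix a unit vector $v$, in $\R^3$ if $M=\R^3$ and in $\R^4$ if $M=S^3$. Let $z=\langle\cdot,v\rangle$ be the height and put $F=\{z=0\}\subset M$. Let $\pi$ be the projection to $F$ along lines parallel to $v$, or along half great circles joining the poles $\pm v$. The image of a curve under $\pi$ is its \textit{shadow}.

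A \textit{wall} is the preimage under $\pi$ of a line, or great circle, of $F$. A \textit{level} is a set $\{z=\text{const}\}$. Finitely many walls cut $F$ into convex \textit{faces}, and finitely many levels cut $M$ into \textit{slabs}.

We begin with diagrams made mostly of \textit{blocks}, in each of which $a$ parallel, coherently oriented strands pass over $b$ others.

\begin{lemma}\label{lem:blocks}
Suppose a diagram $D$ contains disjoint blocks, with $c$ crossings outside them. Let $m$ be $|D|$ plus the sum of $a+b$ over the blocks. Then $\Psi_n(D)-\Wr(D)=O(c+nm)$.
\end{lemma}

\begin{proof}
The Euclidean algorithm dissects an $a\times b$ block into square blocks whose sides sum to at most $a+b$. Cut around all the square blocks, using $O(m)$ bands. One of side $a$ yields $T(a,a)$ or its mirror, with writhe $\pm a^2$. Since $T(a,a+1)$ is a fusion of $T(a,a)$, its $\Psi_n$ is $\pm a^2+O(na)$ by (\ref{eqn:torus}). The remaining diagram has $c$ crossings and $O(m)$ components. Apply (\ref{eqn:apriori}) and Lemma~\ref{lem:split}.
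\end{proof}

The walls cut a link into arcs and circles, which we call \textit{strings}. The \textit{weight} of a crossing is the number of slabs met by both of its strings.

\begin{proposition}\label{prop:writhe}
Let $L$ be a piecewise smooth link in general position with respect to $\pi$, finitely many walls, and levels which cut out at most $p$ slabs. Let $c_0$ be the total weight of its crossings. Suppose that $|L|$ plus the number of points of $L$ on walls and levels is at most $m$. Then for every integer $k\ge1$,
$$\Psi_n(L)-\Wr(L)=O\big(c_0+m^2/k+pknm\big).$$
\end{proposition}

\begin{proof}
\textit{Step 1: separating the slabs.} Let $a_1,\dots,a_r$ be the points, in order, at which a string $\sigma$ meets one level. Their signs alternate. Drag $a_1$ within the level, alongside the shadow of $\sigma$, until it is next to $a_2$. Drag $a_3$ next to $a_4$, and so on. If $r$ is odd, drag $a_r$ until it is next to the wall at which $\sigma$ ends. Do this one point at a time, for all strings and levels. This isotopy inserts a braid just below each level and its reflection just above. Now cancel each adjacent pair of points by a short band in the level. This takes at most $m$ bands.

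Each drag adds two oppositely oriented strands along its path, one on each side of the level. Any other strand crossing this path passes over both, passes under both, or belongs to another such pair lying between them. In each case the crossing signs cancel. The ends of a path contribute $O(p)$ further crossings, so the writhe changes by $O(pm)$.

The paths for one string and one level do not overlap. Hence at most three strands in a given slab follow any part of the shadow of $\sigma$, and none do unless $\sigma$ met that slab. So there are now at most $9c_0+O(pm)$ crossings between strands in the same slab.

The new link meets the levels only next to the walls. In each face choose a disk which contains the crossings and omits those points, so that the boundaries of the disks meet the diagram in $O(m)$ points in all. Over each disk, the link is a stack of at most $p$ separate layers.

\textit{Step 2: gathering strands into bundles.} Consider a disk with $m'$ boundary points. We may move each layer by its own planar isotopy, fixed on the boundary, without changing the link type or the writhe. Shrink the layers into small disjoint disks, each joined to the boundary by disjoint arcs.

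Divide the boundary into $k$ intervals, each with at most $m'/k+1$ points. In a collar of each interval, sort the arcs by layer, so that any two cross at most once. This takes $O(m^2/k+km)$ crossings over all the disks. From the collar, let each of the at most $pk$ resulting bundles run straight to the small disk of its layer. Two bundles then cross at most once.

A bundle may contain strands of both orientations. Two adjacent strands with opposite orientations can be capped off by a flat band at the collar and retracted into the small disk, which preserves the writhe. After $O(m)$ such bands every bundle is coherently oriented, so that bundles cross in blocks.

Each strand passes through at most $pk$ blocks, and there are $O(c_0+m^2/k+pkm)$ other crossings. Lemmas~\ref{lem:blocks} and~\ref{lem:split} finish the proof.
\end{proof}

\section{Projections of measured flows}\label{sec:flows}

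Rest points contribute nothing to helicity, so we remove them from $\Omega$. Every orbit is then $\mu$-null. In \S~\ref{sec:gauss} we express helicity as a mean writhe. In \S~\ref{sec:prisms} we find small regions, met by most orbits, in which orbits can be closed up.

\subsection{The Gauss integral}\label{sec:gauss}

Up to the sign fixed by the orientation, the Gauss forms of $\R^3$ and $S^3$ are
$$\frac{\det(dx,dy,x-y)}{4\pi|x-y|^3}\qquad\text{and}\qquad\frac{(\pi-\theta)\cos\theta+\sin\theta}{4\pi^2\sin^3\theta}\det(x,dx,y,dy),$$
where $\theta$ is the distance from $x$ to $y$ \cite{Kup08}. Let $\gamma,\gamma'$ be disjoint rectifiable arcs. By the area formula, $\int_{\gamma\times\gamma'}|G|$ is the average over $v$ of the number of crossings of $\gamma$ over $\gamma'$, and $\int_{\gamma\times\gamma'}G$ is the average signed number.

\begin{proof}[Proof of Corollary~\ref{cor:main}]
In case (1), invariance of $\mu$ turns the two integrals into $\int|X|$ and $\iint|G(X,X)|$. As $|G|=O(|x-y|^{-2})$, the latter is $O(\|X\|_{3/2}^2)$ by the Hardy--Littlewood--Sobolev inequality.

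In case (2), let $\ell$ be the Lipschitz constant. Fix $y$, let $x$ move along an orbit missing $y$, and put $u=x-y$. Subtracting $X(x)$ from $X(y)$ in the determinant gives
$$|G(X(x),X(y))|=O(\ell\,\omega),\qquad\text{where }\omega=|X(x)\wedge u|/|u|^2 .$$
The direction of $u$ moves straight toward that of $X(x)$ with speed $\omega$, while the direction of $X(x)$ moves with speed at most $\ell$. So the angle between them has derivative at most $\ell-\omega$, and $\int\omega\le\pi+\ell$ over unit time. Hence $\int_{\gamma_x\times\gamma_y}|G|$ is bounded.
\end{proof}

Now let $(\phi,\mu)$ be summable. The \textit{flux} of a Borel set $Y\subset M$ is
$$\Phi(Y)=\int\#\{s\in[0,1):\phi_s(x)\in Y\}\,d\mu(x).$$
This is a measure without atoms. Given $v$, the \textit{crossing measure} $\kappa$ assigns to a subset of $M\times M$ the $\mu\times\mu$-integral of the number of crossings of $\gamma_x$ over $\gamma_y$ which lie in it.

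Parametrize orbits by arclength. By the area formula and Fubini's theorem, almost every $v$ has the following properties, in which case we call it \textit{generic}.
\begin{itemize}
\item Almost every orbit misses the poles, and neither $\pi$ nor $z$ is constant on any subarc of it.
\item The shadows of the $\gamma_x$ have finite mean length, and $\kappa$ is finite.
\item For almost every pair of orbits, the shadows are differentiable and transverse at every crossing.
\end{itemize}
In $S^3$, the statement about length uses that $|d\pi|$ is integrable in $v$. For generic $v$, the \textit{mean writhe} is $W_v=\int\operatorname{sign}\,d\kappa$. The helicity is the average of $W_v$ over $v$.

Fix a generic $v$. By the coarea formula, almost every wall and almost every level has finite flux, is crossed transversely by almost every orbit, and misses both points of $\kappa$-almost every crossing. Choosing at random, we fix a dense sequence of such walls whose pairwise intersections have zero flux. From now on all walls are taken from this sequence. All levels have the same three properties, and meet these walls in sets of zero flux.

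\subsection{Flow boxes and prisms}\label{sec:prisms}

Say that $Y'$ \textit{$\delta$-captures} $Y$ if the orbits which meet $Y$ but not $Y'$ have measure less than $\delta$. We use three standard facts.

First, suppose $\Phi(Y)<\infty$. Almost every point of $Y$ has a first return to $Y$. On the orbits meeting $Y$, the measure $\mu$ is the integral against $\Phi$ of time along the first-return arcs. This is Kac's formula.

Second, for $\rho>0$ such a $Y$ contains a \textit{$\rho$-marker}. This is a Borel subset meeting almost all of the same orbits, in which distinct points of one orbit are more than $\rho$ apart in time. To find one, cover almost all of $Y$ by countably many Borel sets with this separation property, and add points from them greedily.

Third, every point of $\Omega$ is interior to a \textit{flow box}, an embedded product of a disk and an interval in which the flow is vertical translation \cite{CO75}. By a \textit{sub-box} we mean the product of a square and an interval in its interior.

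\begin{lemma}\label{lem:boxes}
Let $\delta>0$. An open subset of the interior of a flow box is $\delta$-captured by the interiors of finitely many sub-boxes contained in it, with disjoint bases. Also, $\Omega$ is $\delta$-captured by the interiors of finitely many disjoint flow boxes.
\end{lemma}

\begin{proof}
The subset projects to an open subset of the disk. Exhaust this, in flux, by disjoint squares which are small enough to lift to sub-boxes. For the second claim, take finitely many flow boxes whose interiors $\delta/2$-capture $\Omega$. Apply the first claim to each in turn, after removing the sub-boxes already chosen.
\end{proof}

A \textit{prism} is a set $P\times[\zeta^-,\zeta^+]$ in the coordinates $(\pi,z)$, bounded by walls and levels, with $P$ a convex polygon. The important point in the next lemma is that $C_\delta$ does not depend on $\Omega_1$ or $\eta$.

\begin{lemma}\label{lem:prisms}
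For each $\delta>0$ there is $C_\delta$ with the following property. For every open $\Omega_1\subset\Omega$ and every $\eta>0$, there are finitely many disjoint prisms $Q\subset\Omega_1$ whose interiors $\delta$-capture $\Omega_1$, with
$$\Phi(\partial Q)<\eta\qquad\text{and}\qquad\sum_Q\Phi(\partial Q)\le C_\delta.$$
\end{lemma}

\begin{proof}
For each of the countably many polygons $P$ bounded by our walls, the function $\zeta\mapsto\Phi(P\times\zeta)$ is integrable. Almost every $\zeta$ is a Lebesgue point of all these functions. Finitely many levels at such heights meet $\Omega_1$ in a set $Y$ which $\delta/3$-captures $\Omega_1$.

Choose $\rho>0$ so that the orbits of period less than $\rho$ have measure less than $\delta/3$. Discard these orbits and take a $\rho$-marker in $Y$. Its flux is at most $\mu(\Omega)/\rho$. As $\Phi|_Y$ is finite and has no atoms, we can cover the marker, up to arbitrarily small flux, by the interiors of finitely many disjoint polygons $P\times\zeta\subset Y$. We may take each to have flux less than $\eta/3$, and their total flux to be at most $\mu(\Omega)/\rho+1$. By Kac's formula we may assume that they $\delta/3$-capture the marker.

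Since $\zeta$ is a Lebesgue point, there are levels $\zeta^-<\zeta<\zeta^+$ arbitrarily near $\zeta$ with $\Phi(P\times\zeta^\pm)$ arbitrarily near $\Phi(P\times\zeta)$. The flux of $\partial P\times[\zeta^-,\zeta^+]$ tends to zero. These prisms work, with $C_\delta=2\mu(\Omega)/\rho+3$.
\end{proof}

Orbits are tame, because they are vertical in flow boxes. We also need them to cross the boundary of a prism tamely.

\begin{lemma}\label{lem:tame}
Suppose a tame link meets a flat disk $\Pi$ in one interior point $a$, where it passes from one side to the other. After an isotopy supported arbitrarily near $a$, it meets $\Pi$ in one point, near which it is polygonal and transverse to $\Pi$.
\end{lemma}

\begin{proof}
We work in a small ball in which the link is one unknotted arc. By the taming theorem for locally tame sets \cite{Bin54}, applied off $\Pi$, we may make the arc locally polygonal in a punctured neighborhood of $a$. By the same theorem, there is a small polyhedral sphere $S$ about $a$ which meets the arc transversely in two points $u,u'$. These lie on opposite sides of $\Pi$. Make $S$ transverse to $\Pi$.

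By linking numbers, a circle of $S\cap\Pi$ encloses $a$ in $\Pi$ exactly when it separates $u$ from $u'$ in $S$. Remove the other circles by compressing along innermost disks of $\Pi$, keeping the sphere which contains $u$ and $u'$. The two extreme circles now cut off disks about $u$ and $u'$, on opposite sides of $\Pi$. Join these disks by the annulus in $\Pi$ between their boundaries, and tilt the annulus.

The new sphere meets $\Pi$ in one circle and the arc in $u,u'$. The subarc inside it is unknotted, since the unknot has no nontrivial summand. Replace it by an unknotted polygonal arc which crosses $\Pi$ once.
\end{proof}

\section{Topological invariance of helicity}\label{sec:proof}

Let $v$ and $v'$ be generic for the two flows of Theorem~\ref{thm:main}. It suffices to show that their mean writhes agree. We identify the flows by $h$, so that there is one measured flow, one flux, and two projections. Each choice below which refers to a projection is made for both, and constants are chosen to work for both. Fix $\eps>0$.

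\subsection{Loops made from orbits}

We make six choices, in the following order.

\medskip
\noindent(1) \textit{The coarse grid.} Choose levels so that the crossings with both points in one slab have $\kappa$-measure less than $\eps$. Let $p$ bound the number of slabs. Given walls, define $b$ at a crossing to be its weight if both of its strings take time less than $1$, and to be $p$ otherwise. As the faces shrink, the strings through almost every crossing shrink to points. So we can choose walls with $\int b\,d\kappa<2\eps$. We call these walls and levels \textit{coarse}.

\medskip
\noindent(2) \textit{Constants.} Choose $\delta$ so that the crossings involving any invariant set of measure less than $5\delta$ have $\kappa$-measure less than $\eps$. Let $m_0$ exceed $C_\delta$ plus the total flux of the coarse walls and levels. Choose $k$, and then $\lambda$, with
$$m_0^2/k<\eps\qquad\text{and}\qquad pkm_0/\lambda<\eps.$$
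Choose $\eta>0$ so that $\eta\lambda$ is a sufficiently small absolute constant.

\medskip
\noindent(3) \textit{Prisms and boxes.} Use Lemma~\ref{lem:boxes} to choose disjoint flow boxes $U_i$. Apply Lemma~\ref{lem:prisms}, for the first projection, to their interiors. Then apply it, for the second projection, to the interiors of the first prisms. In each case remove the poles and the coarse walls and levels beforehand. Finally choose sub-boxes $B$ of the $U_i$ interior to the second prisms, with disjoint bases in each $U_i$ and with height less than $1$. At each of these four stages we $\delta$-capture the previous set.

Thus each $B$ is interior to a prism of each projection. The middle disks of the $B$ have total flux at most $C_\delta$, because their points lie on distinct vertical strands of the $U_i$, each of which crosses the boundary of a prism.

Let $\Gamma$ be a finite union of walls, containing the coarse walls and those which bound the prisms. Let $Y$ be the set of interior points of the middle disks whose strand meets $\Gamma$ in the interior of $B$, both below and above the disk, and does so for both projections. Take $\Gamma$ so fine that $Y$ $\delta$-captures the interiors of the boxes. Order the boxes, and delete the points of $Y$ whose orbits meet $Y$ in an earlier box. Each orbit now meets $Y$ in at most one box.

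\medskip
\noindent(4) \textit{Loops.} Let $A\subset Y$ be a $\rho$-marker. For $y\in A$, let $\alpha_y$ be the orbit arc from $y$ to its first return to $A$. Let $A^\circ$ be the set of $y$ for which $\alpha_y$ is not a closed orbit. Then $\Phi(A^\circ)\le\mu(\Omega)/\rho$.

For $y\notin A^\circ$, put $\ell_y=\alpha_y$. For $y\in A^\circ$, shorten $\alpha_y$ within $B$ so that both ends lie on $\Gamma$. Join the ends by a \textit{hop}, that is, a path in the prism containing $B$ whose shadow is a simple path along $\pi(\Gamma)$. Call the resulting loop $\ell_y$. We push hops slightly into the interior of the prism, and into general position. A hop then crosses an arc at most as often as that arc meets $\Gamma$, and two hops cross at most $C_\Gamma$ times, where $C_\Gamma$ depends only on $\Gamma$.

Take $\rho$ so large that
$$\Phi(A^\circ)\big(\Phi(\Gamma)+C_\Gamma\Phi(A^\circ)\big)<\eps/p,$$
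and that the crossings with a point within time $1$ of $A^\circ$ have $\kappa$-measure less than $\eps/p$.

\medskip
\noindent(5) \textit{Tubes.} By Lusin's theorem, choose a compact, totally disconnected $A_0\subset A$ on which the return time is continuous. Take it so large that, outside a set of $\kappa$-measure $2\eps$, every crossing is between arcs $\alpha_y$ with $y\in A_0$. We may assume that these arcs miss the poles and the sides of the boxes. If $\Phi(A_0)=0$, both mean writhes are $O(\eps)$, which is all we need; so assume $\Phi(A_0)>0$.

Cover $A_0$ by the interiors of finitely many disjoint small polygonal disks $\Delta_j$ in the middle disks. Flow $\Delta_j$ along the nearby arcs $\alpha_y$, from where they first leave the top of their box to where they finally enter its bottom. This sweeps out a \textit{tube} $V_j$. If the disks are small enough, the tubes are disjoint tame balls. Indeed, otherwise compactness would give a point of $A_0$ in the interior of some $\alpha_y$.

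Put $A_j=A_0\cap\Delta_j$. Let $e(y)$ be one more than the number of points of $\alpha_y$ on the boundaries of the prisms. Let $c(y,y')$ be the number of crossings between $\alpha_y$ and $\alpha_{y'}$, plus the number of their points on $\Gamma$, plus $C_\Gamma$. These functions are integrable by Kac's formula, and $\Phi$ has no atoms. So for small enough disks,
\begin{equation}\label{eqn:thin}
\int_{A_j}e\,d\Phi<\eta\qquad\text{and}\qquad\iint_{A_j\times A_j}c\,d\Phi\,d\Phi<\eta^2\qquad\text{for every }j.
\end{equation}

\medskip
\noindent(6) \textit{The fine grid.} Let $\Gamma^*\supset\Gamma$ be a finite union of walls. It cuts orbits into \textit{pieces}. Call a crossing \textit{resolved} if it is the only crossing between its two pieces, and the ranges of $z$ on them are disjoint. Almost every crossing is resolved once the faces are small. Take $\Gamma^*$ so fine that the unresolved crossings have $\kappa$-measure less than $\eps$.

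The parts of the arcs $\alpha_y$, $y\in A_0$, which are not interior to a prism form a compact subset of the interiors of the tubes. We also require that moving a point of this set horizontally, over its own face, keeps it in the interior of its tube.

\subsection{Three links}

Choose $y_1,\dots,y_N\in A_0$ independently, with law proportional to $\Phi$. Put
$$T=N/\Phi(A_0)\qquad\text{and}\qquad n=\lceil T/\lambda\rceil.$$
For integrable $f$ and $g$, the strong laws for averages and for U-statistics \cite{Hoe61} give, almost surely,
$$\frac1T\sum_if(y_i)\to\int_{A_0}f\,d\Phi,\qquad\frac1{T^2}\sum_{i\ne i'}g(y_i,y_{i'})\to\iint_{A_0\times A_0}g\,d\Phi\,d\Phi.$$
We use finitely many such limits, and take $N$ large.

\medskip
\noindent\textit{The link $L_0$.} Take the parts of the arcs $\alpha_{y_i}$ which lie in the tubes. Close each one by a tame monotone strand from the bottom to the top of its box. Choose these strands to be disjoint, and to avoid the tubes which pass through the box. The resulting tame link $L_0$ meets each $U_i$ in a braid. It is the same link for both projections.

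\medskip
\noindent\textit{The link $L_2$.} Now fix one projection, and start with the loops $\ell_{y_i}$. In each face of $\Gamma^*$, replace the shadows of the pieces by simple piecewise smooth arcs with the same ends, two of which cross once if their ends interlace and not at all otherwise. Ends can coincide only within a single loop, and we separate those slightly. Approximate the heights by piecewise linear functions which meet the coarse levels, and the levels bounding the prisms, at the same times as before.

Lastly, inside each prism, change the heights so that each arc has at most one interior extremum. In general position, this is the link $L_2$.

\medskip
\noindent\textit{The link $L_1$.} Apply Lemma~\ref{lem:tame} to $L_0$ at each of its points on the boundary of a prism. By (6), each such point is joined to the corresponding point of $L_2$ by a path in that boundary, interior to a tube. Let $L_1$ equal $L_2$ outside the prisms. Inside them, let it be $L_0$ with its endpoints slid along these paths, by an isotopy supported in the tubes. Then $L_1$ agrees with $L_0$ outside the tubes.

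\begin{lemma}\label{lem:L2}
We have $\Psi_n(L_2)=\big(W_v+O(\eps)\big)T^2$.
\end{lemma}

\begin{proof}
The number $s(y)$ of pieces of $\ell_y$ is integrable, so $\sum_is(y_i)^2=o(N^2)$. Hence there are $o(T^2)$ crossings of loops with themselves. By (4), there are $O(\eps T^2/p)$ crossings involving hops.

If two pieces of different loops have interlaced ends, their original shadows cross. So the remaining crossings of $L_2$ inject into the crossings between the arcs $\alpha_{y_i}$. A coarse string meets the same slabs as before, unless it contains a hop. In that case the original crossing either has $b=p$ or lies within time $1$ of $A^\circ$. By (1) and (4), the total weight of the crossings of $L_2$ is therefore $c_0=O(\eps T^2)$.

Consider the diagram before the heights are changed in the prisms. Each resolved crossing between retained pieces gives exactly one crossing, with the same sign. By (4), (5) and (6), the writhe is then $(W_v+O(\eps))T^2$. Changing the heights affects only crossings with both points in one prism. These have positive weight, so the writhe changes by at most $2c_0$.

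Apply Proposition~\ref{prop:writhe} to the coarse grid, with $m=m_0T$. By (2), its error is $O(\eps T^2)$.
\end{proof}

\begin{lemma}\label{lem:L0}
We have $\Psi_n(L_0)-\Psi_n(L_2)=O(\eps T^2)$.
\end{lemma}

\begin{proof}
First compare $L_1$ and $L_2$, which differ only in the prisms. By the two parts of Example~\ref{exmp:size}, the tangles $L_1\cap Q$ and $L_2\cap Q$ have size bounded by a constant times their number of arcs. This is $O(\eta T)$, since $\Phi(\partial Q)<\eta$. As $\eta\lambda$ is small, Proposition~\ref{prop:local} applies and gives
$$\Psi_n(L_1)-\Psi_n(L_2)=O(nC_\delta T)=O(\eps T^2).$$

Next compare $L_0$ and $L_1$, which differ only in the tubes. The tangle $L_0\cap V_j$ is trivial, and has at most $\eta T$ arcs by (\ref{eqn:thin}).

To bound the size of $L_1\cap V_j$, let $L_1^j$ and $L_2^j$ be the sublinks which come from the points $y_i\in A_j$. By (\ref{eqn:thin}), $L_2^j$ has $O(\eta^2T^2)$ crossings, so $\Ord(L_2^j)=O(\eta T)$ by (\ref{eqn:apriori}). The two sublinks differ only in the prisms, where they have $O(\eta T)$ arcs in total. Example~\ref{exmp:size} and the first part of Proposition~\ref{prop:local} give $\Ord(L_1^j)=O(\eta T)$. Since $L_1\cap V_j=L_1^j\cap V_j$, this tangle has size $O(\eta T)$.

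The tubes contain $N\le C_\delta T$ arcs in total. So Proposition~\ref{prop:local} gives
$$\Psi_n(L_0)-\Psi_n(L_1)=O(nC_\delta T)=O(\eps T^2).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemmas~\ref{lem:L2} and~\ref{lem:L0} hold for both projections, and $\Psi_n(L_0)=\Psi_n(h(L_0))$. So both mean writhes are within $O(\eps)$ of $\Psi_n(L_0)/T^2$. As $\eps$ was arbitrary, they are equal. Averaging over $v$ and $v'$ gives $\Hel(\phi,\mu)=\Hel(\phi',\mu')$.
\end{proof}

\end{document}
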